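\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ex}{\mathcal{E}xt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Range B]{The genera of space curves in the Range B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d,m$ be integers with $\frac{m^2+4m+6}{3}\le d\le m^2-m$ (the Range B). We study Halphen's problem of listing all genera of smooth connected degree $d$ curves $C\subset\PP^3$ with $h^0(\Ii_C(m-1))=0$. For each $m$ we give the complete list for all but $O(m^{3/2})$ of the roughly $2m^2/3$ degrees in this range. Halphen gaps occur for a proportion of the degrees tending to $13/20$, contrary to a conjecture of Ballico and Ellia. For every pair $(d,m)$ in the Range B we show that the largest genus is the one conjectured by Hartshorne and Hirschowitz, and that all gaps lie within $2m$ of it.
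\end{abstract}

\maketitle

\section{Introduction}

Fix integers $m\ge5$ and $d>0$. We say that $g$ is \emph{realized} for $(d,m)$ if some smooth connected curve $C\subset\PP^3$ of degree $d$ and genus $g$ has $h^0(\Ii_C(m-1))=0$. Halphen's problem \cite{Hal} is to find the realized genera. The largest is denoted by $G(d,m)$. An integer $0\le g<G(d,m)$ which is not realized is a \emph{Halphen gap}. Set
$$G_A(d,m):=1+(m-1)d-\binom{m+2}{3}.$$

In the Range C, $d>m^2-m$, Gruson and Peskine computed $G(d,m)$ \cite{GP1}, and gaps were found by Ellia and Dolcetti \cite{E1,D}. In the Range A, $\frac{m^2+4m+6}{6}\le d<\frac{m^2+4m+6}{3}$, Ballico and Ellia \cite{BE} completed the work of \cite{Fl,BBEM} for $m\ge13.8\cdot10^5$. They proved that $G(d,m)=G_A(d,m)$ and that there are no gaps when $d<\frac{m^2+4m+6}{4}$.

Much less is known in the Range B,
$$\frac{m^2+4m+6}{3}\le d\le m^2-m .$$
Hartshorne and Hirschowitz \cite{HH3} constructed curves of a certain genus $G_B(d,m)$ and conjectured that it is maximal. This was proved for $O(m)$ degrees at the two ends of the range (\cite{H2,GP3,E2,ES,St}; see also \cite{MS}). Ballico and Ellia asked whether all $0\le g\le G_B(d,m)$ are realized (\cite[Question 1]{BE}). They conjectured that this can fail only for a very small set of pairs close to the Range C. Here we determine the realized genera for almost all pairs in the Range B.

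We need some notation. For $p\ge0$ set $\varphi(p):=\lfloor p(p+1)/6\rfloor$, except that $\varphi(6):=6$ and $\varphi(8):=11$. Set
$$A_n:=\binom{m+2}{2}+\binom{n+2}{2}-\varphi(m-n).$$
Given $(d,m)$ in the Range B, let $n$ be the largest integer with $0\le n\le m-4$ and $A_n-n\le d$. It exists unless $(d,m)$ is $(22,6)$ or $(34,8)$. We leave these two pairs out of the Range B and treat them in Remark \ref{two}. Set
\begin{gather*}
p:=m-n,\qquad r:=\max\{0,A_n-d\},\\
g_b:=G_A(d,m)+\binom{n+2}{3}+\frac{(n+2-b)(n+1-b)}{2},\\
c_b:=(p-1)\Big(d+b-\frac{m^2+mn+n^2+4m+5n+6}{3}\Big).
\end{gather*}
We have $0\le r\le n$, and $c_b$ is a non-negative integer for $b\ge r$. The number $A_n$ is the one called $A(m,m+n-1)$ in \cite{MS}, and
$$G_B(d,m)=g_r .$$
Set $g_*:=g_2$ if $r\le2$ and $g_*:=g_r-r+2$ if $r\ge2$. Finally, consider the open intervals (possibly empty)
$$J_0:=(g_1,\ g_0-c_0/2),\qquad J_b:=(g_{b+1},\ g_b-c_b)\quad(1\le b\le n).$$
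The list of genera is as follows.

\begin{theorem}\label{i1}
Take $(d,m)$ in the Range B with $d\le m^2-6m^{3/2}$. Assume $r\ge2$ or $c_1\ge2n$. An integer $g$ is realized if and only if $0\le g\le G_B(d,m)$ and
$$g\le g_*\quad\text{or}\quad g\notin J_r\cup\dots\cup J_n.$$
If $r\le1$ and $c_1<2n$, the same criterion holds for all $g\notin[g_1-c_1,\ g_1-c_1/2)$.
\end{theorem}

For fixed $m$ the last sentence concerns only $O(m\log m)$ degrees. The next result has no restriction on the pair.

\begin{theorem}\label{i2}
Take any $(d,m)$ in the Range B.
\begin{enumerate}
\item[(i)] $G(d,m)=G_B(d,m)$.
\item[(ii)] Every integer $0\le g\le G_B(d,m)-2n-1$ is realized.
\item[(iii)] If $r\le b\le n$ and $d+b<A_n+\varphi(p)-\varphi(p-1)$, then every integer $g\in J_b$ with $g>g_*$ is a Halphen gap.
\end{enumerate}
\end{theorem}

Part (i) is the Hartshorne--Hirschowitz conjecture. The conjecture of Ballico and Ellia, on the other hand, is false.

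\begin{corollary}\label{i3}
Among the degrees $d$ with $(d,m)$ in the Range B, the proportion of those having a Halphen gap tends to $13/20$ as $m\to\infty$.
\end{corollary}

\begin{example}
Gaps begin very near the Range A. If $d=A_1$ and $c_0=0$, Theorem \ref{i2} shows that $G(d,m)-1$ is a gap. Thus $G(26,6)=79$ and $78$ is not realized. For $(d,m)=(3847,100)$ we have $n=10$, $r=5$ and $c_5=0$. By Theorem \ref{i1} the realized genera are $0,1,\dots,209392$ and $209395$.
\end{example}

For the $O(m^{3/2})$ degrees where our list is incomplete, at most $2n$ genera remain undecided. The interval left out in Theorem \ref{i1} leads to the following problem.

\begin{question}
Let $\Ff$ be a rank $2$ reflexive sheaf on $\PP^3$ with given Chern classes and $h^0(\Ff(-1))=0$. How many of its singular points may lie on a line?
\end{question}

\section{A roadmap}

Hartshorne \cite{H2} studies the rank $2$ sheaf attached to a single section of a twist of $\omega_C$. In section \ref{Sl} we use all sections of $\omega_C(1-m)$ at once, and we take the Harder--Narasimhan filtration of the resulting sheaf on a general plane. If the genus is near $G_B(d,m)$, its part of non-negative slope has rank $2$ and comes from a sheaf $\Ff$ on $\PP^3$. Then $C$ is residual to a curve $Y$ of small degree in the zero scheme of a section of a twist of $\Ff$. Bogomolov's inequality was applied to plane sections in \cite{GP2}. Macr\`i and Schmidt \cite{MS} proposed to attack the Range B through destabilizing subobjects of $\Ii_C$, and singled out those of high rank as the main difficulty.

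If $Y$ is a plane curve of degree $b$, the genus lies between $g_b-c_b$ and $g_b$. If $Y$ is not planar, it is at most $g_*$. This produces the gaps, much as unstable planes produce Mir\'o-Roig's gaps for $c_3$ \cite{MR}.

The remaining sections reverse the process. The upper half of $[g_b-c_b,g_b]$ is obtained from Hirschowitz's sheaves (section \ref{Sa}). For the lower half $Y$ must pass through singular points of $\Ff$, so in section \ref{Sc} we construct sheaves whose singular points are coplanar. Section \ref{Sg} covers the genera up to $G_A(d,m)$. In section \ref{Sb} we fill in the intermediate genera by putting a double line of variable genus in $Y$. In sections \ref{Sp}--\ref{Sb} the letters $n$ and $p$ are variables.

\section{Preliminaries}\label{Sp}

The base field is $\mathbb C$. A curve is locally Cohen--Macaulay of pure dimension $1$. The empty set counts as a plane curve of degree $0$.

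A rank $2$ reflexive sheaf $\Ff$ on $\PP^3$ has \emph{type $(p,\theta,w)$} if
$$c_1(\Ff)=p-3,\quad \chi(\Ff)-\chi(\Ff(-1))=\theta,\quad \chi(\Ff(-1))=-w,\quad h^0(\Ff(-1))=0.$$
By Riemann--Roch its Chern classes satisfy
\begin{equation}\label{rr}
\begin{gathered}
4c_2(\Ff)-c_1(\Ff)^2=p^2-1-4\theta,\\
c_3(\Ff)+2w=c(p,\theta):=(p-1)\Big(\frac{p(p+1)}6-\theta\Big).
\end{gathered}
\end{equation}
The number $c_3(\Ff)$ is the length of $\Ex^1(\Ff,\Oo)$ (\cite{H1}). We call $\Ff$ \emph{curvilinear} if at each singular point it is $\Oo^3/\Oo\cdot(x_1,x_2,x_3^k)$ for some local coordinates $x_i$. The point is \emph{ordinary} if $k=1$.

We use the following known results.

\smallskip
(F1) (\cite{H2}; see \cite[Introduction]{MS} for this form.) If $\Ff$ has type $(p,\theta,w)$ and $p\ge4$, then $\theta\le\varphi(p)$. If also $\theta>\varphi(p-1)$, then $h^2(\Ff(-1))=0$, and hence $w\ge0$.

(F2) (\cite{Hi2}; see also \cite{HH3}.) Let $k_1,k_2,k_3$ be integers with $k_1k_2\equiv k_3\pmod2$ and $0\le k_3\le4k_2-k_1^2-4$. Assume $k_3\ne0$ if $4k_2-k_1^2\in\{7,15\}$. There is a curvilinear rank $2$ reflexive sheaf $\Ff$ with Chern classes $k_i$ such that, for each $t\ge-2-k_1/2$, at most one of the groups $H^i(\Ff(t))$ is non-zero.

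(F3) (Grauert--M\"ulich descent, \cite[\S3.1]{HL}.) Let $E$ be reflexive on $\PP^3$, $H$ a general plane, and $F$ a term of the Harder--Narasimhan filtration of $E|_H$. If $\mu_{\min}(F)-\mu_{\max}(E|_H/F)>1/2$, then $F$ is the restriction of a saturated subsheaf of $E$. Indeed, the relative tangent bundle of the point-plane incidence variety over $\PP^3$ restricts to $\Omega_H(1)$, which is stable of slope $-1/2$. So the obstruction $F\otimes\Omega_H(1)\to E|_H/F$ vanishes.

(F4) (\cite{GP1}.) Let $\Gamma$ be a general plane section of a smooth connected curve, $\sigma$ the least degree of a plane curve containing $\Gamma$, and $\eta_j:=h^1(\Ii_\Gamma(j-1))-h^1(\Ii_\Gamma(j))$. Then $\eta_j=j+1$ for $0\le j<\sigma$. From $j=\sigma-1$ on, the sequence is first constant and then strictly decreasing until it vanishes.

(F5) (\cite{H3}.) A non-planar curve of degree $b$ has $b\ge2$ and $p_a\le\binom{b-1}2-(b-2)$.

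(F6) (\cite{Hi1}.) A general rational curve of any degree in $\PP^3$ has maximal rank.

(F7) (\cite{HH2}.) Let $X$ be a nodal curve in a smooth variety. On a smooth component, $N_X$ is the positive elementary transform of the normal bundle of that component at the nodes, in the directions of the other branches. If $h^1(N_X)=0$ and $H^0(N_X)$ maps onto $T^1_{X,o}$ for each node $o$, then $X$ is smoothable. Both conditions hold for the union of a smooth $X'\subset\PP^3$ with $h^1(N_{X'})=0$ and a line meeting it quasi-transversally at one or two points.

\begin{lemma}\label{genus}
Let $\Ff$ have type $(p,\theta,w)$ with $n:=m-p\ge0$. Let $X$ be a curve which is the zero scheme of a section of $\Ff(n+3)$, and $C\subseteq X$ a curve of degree $d$ and arithmetic genus $g$. There are a curve $Y\subseteq X$ and an integer $0\le z\le c_3(\Ff)$ such that
\begin{gather}
\theta=\binom{m+2}2+\binom{n+2}2-d-\deg Y,\label{deg}\\
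g=G_A(d,m)+\binom{n+3}3-\chi(\Oo_Y(n))-w-z.\label{gen}
\end{gather}
If $Y\cap\Sing\Ff=\emptyset$, then $z=0$. If $h^1(\Oo_Y(n))=0$, then $h^0(\Ii_C(m-1))=0$.
\end{lemma}

\begin{proof}
Dualizing $0\to\Oo(-n-3)\to\Ff\to\Ii_X(m)\to0$ gives
$$\Oo(n)\to\omega_X(1-m)\to\Ex^1(\Ff,\Oo(-3))\to0.$$
Set $T:=\Ii_C/\Ii_X$ and $T':=\Ex^2(T,\Oo(-3-m))$. The sheaf $T'$ is a pure quotient of $\omega_X(1-m)$. Let $\Oo_Y(n)$ be the image of $\Oo(n)\to T'$ and $z$ the length of the cokernel, which is a quotient of $\Ex^1(\Ff,\Oo(-3))$. Then $\deg Y=\deg X-d$, and restriction to a general plane gives (\ref{deg}).

By Serre duality $h^i(T(m-1))=h^{1-i}(T')$. Also $\chi(\Ii_C(m-1))=g-G_A(d,m)$, $\chi(\Ii_X(m-1))=\binom{n+3}3-w$ and $h^0(\Ii_X(m-1))=0$. Now use $0\to\Ii_X\to\Ii_C\to T\to0$.
\end{proof}

\begin{lemma}\label{res}
Let $\Ff$ be curvilinear and $1$-regular, of type $(p,\theta,w)$, with $n:=m-p\ge0$. Let $Y$ be a curve of embedding dimension at most $2$ such that $\Ii_Y(n+2)$ is spanned, $h^0(\Ii_Y(n+1))\ne0$ and $h^1(\Oo_Y(n))=0$. Set $Z:=Y\cap\Sing\Ff$. If $Z\ne\emptyset$, assume that its points are ordinary and that $Y$ is a smooth plane curve of degree at most $n$. If $d>0$ satisfies (\ref{deg}), then the integer (\ref{gen}) with $z=\sharp Z$ is realized for $(d,m)$.
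\end{lemma}

\begin{proof}
Define $\Ii_Y\Ff\subseteq\Gg\subseteq\Ff$ by letting $\Gg/\Ii_Y\Ff$ be the largest finite length subsheaf of $\Ff|_Y$. At $o\in Z$ we may write $\Ff=\Oo^3/\Oo\cdot(x_1,x_2,x_3)$ and $Y=\{x_1=x_2=0\}$. Hence $\Gg/\Ii_Y\Ff\cong\Oo_Z$, generated by the third basis vector. The sheaf $\Ii_Y\Ff(n+3)$ is spanned. If $Z\neq\emptyset$, its $H^1$ vanishes by the Koszul resolution of $\Ii_Y$ and $1$-regularity. So $\Gg(n+3)$ is spanned. Take a general section $\sigma$ and let $X$ be its zero scheme as a section of $\Ff(n+3)$.

At a singular point of $\Ff$ the coordinate $\sigma_3$ is a unit, and $X$ has equations $\sigma_3x_i=\sigma_ix_3^k$, $i=1,2$. Thus $X$ is a smooth curve there. Near $Z$ we have $\sigma_1,\sigma_2\in\Ii_Y$, so $X=Y$.

Now remove $\Sing\Ff$ and blow up $Y$. Locally $\Ii_Y=(x_1,f(x_2,x_3))$, so the blow-up has at most one singular point over each point of $Y$. On it $\sigma$ gives a general section of a spanned rank $2$ bundle. Its zero scheme avoids the singular locus, is a smooth curve, and meets the exceptional divisor in a finite set. On an exceptional fibre the section is a pair of linear forms, and the vanishing of both is four conditions. Hence the curve meets each fibre in at most one reduced point, and it embeds in $\PP^3$. Moreover $X=Y$ at the generic points of $Y$. So $X=C\cup Y$ with $C$ smooth and $C\cap Y$ finite.

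Let $U$ be the complement of $\Sing\Ff$ and of a fixed surface of degree $n+1$ containing $Y$. Then $C\cap U$ is dense in $C$. Since $\Ff(1)$ is spanned, $H^0(\Gg(n+3))$ maps onto the sum of the fibres at any two distinct points of $U$. So the triples $(\sigma,o,o')$, with $o\ne o'$ zeros of $\sigma$ in $U$, form an irreducible variety. If the general $C$ were reducible, the pairs on one component and those on different components would give distinct components of this variety. Thus $C$ is connected. Apply Lemma \ref{genus}; its proof returns the given $Y$ and $z=\sharp Z$.
\end{proof}

Unless we prescribe $Z$, we move $Y$ so that $Z=\emptyset$.

\begin{remark}\label{extr}
We recall the extremal curves of \cite{MDP}. For $b\ge2$ and $a\ge0$ let $Y_{b,a}$ have ideal
$$(x_0^2,\ x_0x_1,\ x_1^2P,\ x_0G-x_1PF),$$
where $P(x_1,x_2,x_3)$, $F(x_2,x_3)$, $G(x_2,x_3)$ are general forms of degrees $b-2$, $a$, $a+b-2$. The generators have degree at most $\max\{b,a+b-1\}$. The last one is smooth along $L:=\{x_0=x_1=0\}$, so the embedding dimension is at most $2$. The curve contains the plane curve $x_0=x_1P=0$ of degree $b-1$, whose ideal sheaf in $Y_{b,a}$ is $\Oo_L(a-1)$. Hence, for $n\ge b-2$, we have $h^1(\Oo_{Y_{b,a}}(n))=0$, and $\chi(\Oo_{Y_{b,a}}(n))$ exceeds by $b-2+a$ the value for a plane curve of degree $b$.
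\end{remark}

\section{Numerical lemmas}

Write each integer $y\ge1$ as $y=\binom{\lambda+1}2+\delta$ with $1\le\delta\le\lambda+1$. Set $\lambda(y):=\lambda$,
$$\Phi(y):=\binom{\lambda+2}3+\binom{\delta+1}2,\qquad \theta(y):=y+\binom{m+2}2-d,$$
and $\Phi(0):=0$. We have
\begin{equation}\label{phi}
\Phi(y)-\Phi(y-1)=\delta,\qquad \Phi(y)=y+\Phi(y-\lambda-1).
\end{equation}
For $n=\lambda$ and a plane curve $Y$ of degree $\lambda+1-\delta$, formulas (\ref{deg}) and (\ref{gen}) read
\begin{equation}\label{plane}
\theta=\theta(y),\qquad g=G_A(d,m)+\Phi(y)-w-z.
\end{equation}
The function $\varphi$ is non-decreasing, and $\varphi(q)\ge q-1$.

\begin{lemma}\label{sum}
Let $y_0,y_1,\dots$ be non-negative integers, almost all zero, such that
\begin{equation}\label{grow}
y_i\ge y_{i+1}+\lambda(y_{i+1})+2\quad\text{whenever }y_{i+1}>0.
\end{equation}
Then $\sum y_i\le\Phi(y_0)$.
\end{lemma}

\begin{proof}
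We may assume $y_1>0$. By (\ref{phi}), $\Phi(y)-y$ is non-decreasing and equals $\Phi(y_1)$ at $y=y_1+\lambda(y_1)+2$. Thus $y_0+\Phi(y_1)\le\Phi(y_0)$. Use induction.
\end{proof}

\begin{lemma}\label{mac}
Let $R$ be the polynomial ring in three variables, and $U$ a subspace of dimension $u>0$ of a graded piece of a free $R$-module. Then $\dim R_1U\ge u+\lambda(u)+2$.
\end{lemma}

\begin{proof}
In rank $1$ this is Macaulay's theorem, the bound being attained by lexicographic segments. In general, passing to initial terms, we may assume $U=\bigoplus U_j$ with the $U_j\ne0$ in different summands. Add the inequalities for the $U_j$, and use $\lambda(u)+1\le\sum(\lambda(\dim U_j)+1)$.
\end{proof}

\begin{lemma}\label{slopes}
Let $\nu_1\ge\dots\ge\nu_\rho\ge2$, $\rho\ge3$, be real numbers with integer sum $S$. Set $S_2:=\nu_1+\nu_2$. An integer $\chi$ is at most $\varphi(S-2)$ in each of the following cases:
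\begin{enumerate}
\item[(i)] $\nu_1-\nu_2\le\frac12$, $\nu_2-\nu_3\le\frac12$ and $6\chi\le3\sum\nu_i(\nu_i-1)$;
\item[(ii)] $6\chi\le S_2(S_2-1)+3\sum_{i\ge3}\nu_i(\nu_i-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that the given bound for $6\chi$ is strictly less than $(S-1)(S-2)$, for real $S$. Assume $\rho=3$. In case (i) use $3\sum\nu_i^2-S^2=\sum_{i<j}(\nu_i-\nu_j)^2\le3/2$. In case (ii) the difference is $2S_2(\nu_3-1)-2\nu_3^2+2\ge2\nu_3(\nu_3-2)+2>0$. Each further term $\nu$ adds $3\nu^2-3\nu$ to the bound, and adds the larger quantity $2S\nu+\nu^2-3\nu$ to $(S-1)(S-2)$.
\end{proof}

\section{Curves of large genus}\label{Sl}

\begin{proposition}\label{str}
Let $C$ be a smooth connected curve of degree $d\le m^2-m$ and genus $g>G_A(d,m)$, with $h^0(\Ii_C(m-1))=0$. There is an integer $y\ge1$ such that, setting $q:=m-\lambda(y)$,
$$g\le G_A(d,m)+\Phi(y),\qquad q\ge3,\qquad\theta(y)\le\varphi(q).$$
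If $q\ge4$ and $\theta(y)>\varphi(q-1)$, there are a sheaf $\Ff$ of type $(q,\theta,w)$ with $\theta\ge\theta(y)$ and a section of $\Ff(\lambda(y)+3)$ whose zero scheme is a curve containing $C$.
\end{proposition}

\begin{proof}
Set $V:=H^0(\omega_C(1-m))=\Ext^1(\Ii_C(m),\Oo(-3))$ and $h:=\dim V$. Riemann--Roch gives $g\le G_A(d,m)+h$, so $h>0$. The universal extension
$$0\to V^*\otimes\Oo(-3)\to E\to\Ii_C(m)\to0$$
has homological dimension at most $1$ and is locally free outside a finite set. Thus $E$ is reflexive. We have $h^0(E(-1))=0$.

Let $H$ be a general plane and $\Gamma:=C\cap H$. The bundle $E_H:=E|_H$ is an extension of $\Ii_\Gamma(m)$ by $V^*\otimes\Oo_H(-3)$. Let $\mu_1\ge\mu_2\ge\cdots$ be its Harder--Narasimhan slopes, each repeated according to rank. Let $F\subseteq E_H$ be the part of non-negative slope and $\rho$ its rank. Then $\Hom(F,\Oo_H(-j))=0$ for $j>0$, and $h^0(F)=h^0(\Ii_\Gamma(m))$. By (F3),
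\begin{equation}\label{top}
\mu_1>0\ \Longrightarrow\ \mu_1-\mu_2\le1/2,
\end{equation}
since otherwise $E$ would contain $\Oo(\mu_1)$.

\quad (a) Assume $\rho\le1$. By (\ref{top}), $F$ is $0$ or $\Oo_H$, so $h^0(\Ii_\Gamma(m))\le1$. Set $y_i:=h^1(\Ii_\Gamma(m+i))$ and $y:=y_0$. The restriction sequences give $h\le\sum y_i$. We have $\theta(y)=h^0(\Ii_\Gamma(m))\le1$, and hence $y\le(m^2-5m)/2<\binom{m-2}2$.

Set $\eta:=y_i-y_{i+1}$. If $\eta<m$, then (F4) gives $y_{i+1}\le\binom\eta2$. If $\eta\ge m$, the same inequality follows from $y_{i+1}\le y$. This is (\ref{grow}), so $h\le\Phi(y)$. Here $q\ge4$ and $\theta(y)\le\varphi(q-1)$, so we are done.

\quad (b) From now on $\rho\ge2$. Let $M_i$ be the image of $H^0(\omega_C(1-m-i))$ in $H^0(\omega_C(1-m-i)|_\Gamma)$. Set $y_i:=\dim M_i$ and $y:=y_0$. Then $h=\sum y_i$. We have $h^0(E_H/F)=0$ and $h^2(E_H/F)=\dim\Hom(E_H,\Oo_H(-3))=h-y$. Since $\chi(E_H)=h+\binom{m+2}2-d$, we get
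\begin{equation}\label{chi}
\theta(y)\le\chi(F).
\end{equation}

The map $F\to\Ii_\Gamma(m)$ is non-zero. Let $K\subseteq V^*\otimes\Oo_H(-3)$ be its kernel, and write its image as $f\mathcal J$, where $f$ is a form of degree $a\le m$ and $\mathcal J\subseteq\Oo_H(m-a)$ has finite colength.

\quad\emph{Claim 1:} $f$ vanishes at no point of $\Gamma$.

\quad\emph{Proof of Claim 1:} The divisor of $f$ depends algebraically on $H$, and the variety of pairs $(o,H)$ with $o\in C\cap H$ is irreducible. So if $f$ vanishes at one point of $\Gamma$, it vanishes on $\Gamma$. Then $f\colon\Oo_H(m-a)\to\Ii_\Gamma(m)$ lifts to $E_H$, and the lift lands in $F$. Hence $F=K\oplus\Oo_H(m-a)$. Since $\Hom(F,\Oo_H(-3))=0$, we get $K=0$, contradicting $\rho\ge2$.

Set $\Gg:=K^\vee(-3)$, a bundle of rank $\rho-1$. Each $v\in V$ gives a section $\iota(v)$ of $\Gg$, and these sections span $\Gg$ generically.

\quad\emph{Claim 2:} $\iota$ induces an injection $M_0\to H^0(\Gg)$ which preserves the relations whose coefficients are linear forms.

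\quad\emph{Proof of Claim 2:} Assume that $\sum\ell_jv_j$ vanishes on $\Gamma$, with $\ell_j$ linear. Its class in $\Ext^1(\Ii_\Gamma(m),\Oo_H(-2))$ is zero. So the map $\sum\ell_jv_j\colon V^*\otimes\Oo_H(-3)\to\Oo_H(-2)$ extends to $E_H$. The extension kills $F$, and hence $\sum\ell_j\iota(v_j)=0$. In particular $\iota$ factors through $M_0$.

Now assume $\iota(v)=0$. Then the inclusion $f\mathcal J\subseteq\Ii_\Gamma(m)$ lifts to the extension $E_v$ of $\Ii_\Gamma(m)$ by $\Oo_H(-3)$ with class $v$. Suppose that $v(o)\ne0$ for some $o\in\Gamma$. Then $E_v$ is free at $o$, so near $o$ the lift extends to the double dual of $f\mathcal J$. By Claim 1 this double dual is $\Oo_H(m)$ near $o$. Thus the identity of $\Oo_H(m)$ factors locally through $\Ii_\Gamma(m)$, which is absurd. So $v|_\Gamma=0$.

\quad (c) Fix a linear form $x$ with no zero on $\Gamma$. Send $\xi\in M_i$ to the rational section $\iota(x^i\xi)/x^i$ of $\Gg(-i)$. By Claim 2 these maps are injective and commute with the multiplications $M_{i+1}\to M_i$ by linear forms. Embed $\Gg$ in a sum of line bundles and clear denominators. Lemma \ref{mac} then gives (\ref{grow}), and so $h\le\Phi(y)$.

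Set $\nu_i:=\mu_i+2$ and $S:=\sum_{i\le\rho}\nu_i=c_1(F)+2\rho$. On a general line $\Gg$ splits with degrees $a_j\ge0$, where $\sum a_j=m-a-c_1(F)-3(\rho-1)$. Restricting all twists $\Gg(-i)$, $i\ge0$, to this line gives
$$y\le h^0(\Gg)\le\sum_j\binom{a_j+2}2\le\binom{\sum a_j+\rho}{2}.$$
Thus $\lambda(y)\le\sum a_j+\rho-2$, that is,
\begin{equation}\label{qS}
q\ge S-1+a\ge3.
\end{equation}

\quad (d) By Bogomolov's inequality, a semistable sheaf on $H$ of rank $k$ and slope $\nu-2$ has $\chi\le k\nu(\nu-1)/2$. By (\ref{top}) we have $\mu_1-\mu_2\le1/2$.

Assume $\rho\ge3$. If $\mu_2-\mu_3\le1/2$, case (i) of Lemma \ref{slopes} applies to $\chi(F)$. Otherwise (F3) extends the rank $2$ term of the filtration to a reflexive subsheaf of $E$. By (F1) that term has $\chi\le\varphi(S_2-1)\le S_2(S_2-1)/6$, so case (ii) applies. In both cases (\ref{chi}) and (\ref{qS}) give $\theta(y)\le\varphi(S-2)\le\varphi(q-1)$.

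Assume $\rho=2$. Then $\mu_1=\mu_2$, since otherwise they would be distinct integers. If $\mu_1=0$, then $\theta(y)\le2=\varphi(3)$ and we are done. If $\mu_1\ge1/2$, then (F3) gives $F=\Ff|_H$ with $\Ff\subseteq E$ of type $(S-1,\chi(F),w)$ for some $w$. By (F1), $\theta(y)\le\varphi(S-1)\le\varphi(q)$. If $\theta(y)>\varphi(q-1)$, then (\ref{qS}) forces $q=S-1$ and $a=0$. So the image of $\Ff\to\Ii_C(m)$ is $\Ii_X(m)$ with $X\supseteq C$ of codimension $2$, and its kernel is $\Oo(-\lambda(y)-3)$. This is the required section (\cite[Theorem 4.1]{H1}).
\end{proof}

\section{Assertion $A(p,\theta,w)$}\label{Sa}

\quad{\bf Assertion} $A(p,\theta,w)$: There is a curvilinear $1$-regular sheaf of type $(p,\theta,w)$.

\begin{lemma}\label{A}
Assume $1\le\theta\le\varphi(p)$ and $0\le2w\le c(p,\theta)$. If $w=0$ or $\theta\ge\max\{13,w\}$, then $A(p,\theta,w)$ is true.
\end{lemma}

\begin{proof}
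First we check that $A(p-1,\theta,w)$ implies $A(p,\theta,w)$. Take $\Ff$ for the former, and let $\Ff'$ be the cokernel of a general map $\Oo(-2)\to\Ff\oplus\Oo(-1)$. There is an exact sequence $0\to\Ff\to\Ff'\to\Oo_H(-1)\to0$ with $H$ a general plane. The new singular points are the zeros of a general section of $\Ff(2)$ on $H$, and they are ordinary. The sequence gives the type and the regularity.

The sheaves $\Oo\oplus\Oo(-1)$, $\Oo^2$ and the cokernel of a general map $\Oo(-1)\to\Oo^3$ have types $(2,1,0)$, $(3,2,0)$ and $(4,3,0)$. This settles $p\le4$.

Let $p\ge5$ and set $u:=p(p-1)/6-\theta$. If $2w<(p-5)(u-1)$, then $u>1$. So $\theta\le\varphi(p-1)$ and $2w\le(p-2)u=c(p-1,\theta)$, and we use induction.

If $2w\ge(p-5)(u-1)$, the Chern classes prescribed by (\ref{rr}) satisfy the congruence and the inequalities of (F2). In an exceptional case of (F2), $p$ is even and $(p^2-16)/4\le\theta\le\varphi(p)$, so $p\in\{6,8\}$. Then $w=0$ and $c(p,\theta)=0$, contradicting $\theta\le\varphi(p)<p(p+1)/6$. Take $\Ff$ as in (F2). From $\chi(\Ff(-1))\le0\le\chi(\Ff)$ we get $h^0(\Ff(-1))=h^2(\Ff(-1))=h^1(\Ff)=0$. By duality $h^3(\Ff(-2))=h^0(\Ff(1-p))=0$. So $\Ff$ is $0$-regular.
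\end{proof}

\section{Sheaves with coplanar singular points}\label{Sc}

We deform a sheaf which is singular along a rational curve. Degenerations of this kind are used in \cite{HH1,Hi2,JMT}; here we must also control the position of the singular points.

\begin{proposition}\label{copl}
Assume $p\ge27$. Set $\gamma:=\lfloor p^2/4\rfloor-\theta$ and $c:=c(p,\theta)$, and assume $0\le c\le\gamma$. There is a $0$-regular sheaf of type $(p,\theta,0)$ whose singular points are $c$ ordinary points of a plane.
\end{proposition}

\begin{proof}
Write $p=2t+5-\epsilon$ with $\epsilon\in\{0,1\}$. Set $t_0:=t$, $t_1:=t-\epsilon\ge11$, $N_i:=\binom{t_i+3}3$ and $l:=N_0+N_1-t\gamma-1$. Expanding the definitions gives
$$c=(p-1)\gamma-2(N_0+N_1)=(4-\epsilon)\gamma-2-2l.$$
Hence $\gamma\ge(t+1)(t+3-\epsilon)/3$ and $l\ge\gamma-1$. Set
$$a_1:=\Big\lfloor\frac{N_1-1}{t_1}\Big\rfloor=\Big\lfloor\frac{t_1^2+6t_1+11}6\Big\rfloor,\quad a_0:=\gamma-a_1,\quad q_i:=N_i-1-t_ia_i.$$
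Then $a_0\ge(t^2+2t-5)/6\ge2t+1$ and $0\le q_1<t$. Since $q_0+q_1+1-\epsilon a_1=l$, we get $q_0\ge\epsilon a_1$.

\quad (a) Let $W_0,W_1$ be general rational curves of degrees $a_0,a_1$ through a point $o$. By (F6) we have $h^0(\Ii_{W_i}(t_i))=q_i$. We also have $h^0(\Ii_{W_1}(t_1-1))=0$, because $a_1\ge(t_1^2+4t_1+6)/6$.

We claim that $h^0(\Ii_{W_0\cup W_1}(t))=0$. Specialize $W_0$, as a stable map of genus $0$, to a connected union of lines containing $o$, with $t+1$ lines in one plane and $t$ lines in another. A form of degree $t$ vanishing on it contains both planes. If it also vanishes on $W_1$, then it is zero, since $h^0(\Ii_{W_1}(t-2))=0$. The claim follows by semicontinuity.

Choosing points one at a time, we get sets $Q_i\subset W_{1-i}\setminus\{o\}$ with $\sharp Q_i=q_i$ and $h^0(\Ii_{W_i\cup Q_i}(t_i))=0$, $i=0,1$.

\quad (b) Let $\mathbf P\to\PP^3$ be the bundle of rank $1$ quotients of $\mathcal V:=\Oo\oplus\Oo(-\epsilon)$. The two summands give disjoint sections $\Sigma_0,\Sigma_1$, with normal bundles $\Oo(\epsilon),\Oo(-\epsilon)$. Let $B\subset\mathbf P$ be the union of $W_0\subset\Sigma_0$, $W_1\subset\Sigma_1$ and the fibres over $\{o\}\cup Q_0\cup Q_1$. It is a nodal tree of rational curves, on which $\Oo_{\mathbf P}(1)$ has degree $l$. By (a), no non-zero element of $H^0(\mathcal V(t))$ vanishes on $B$.

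The restriction of $N_B$ to $W_1$ is the sum of $N_{W_1/\PP^3}$ and a line bundle of degree $q_0+1-\epsilon a_1>0$. The normal bundles of the other components are spanned. So $N_B$ is spanned on each component. As $B$ is a tree, $N_B$ is spanned and $h^1(N_B)=0$. Thus $B$ is smoothable.

A smoothing is a map $\psi\colon\PP^1\to\PP^3$ of degree $\gamma$ with a quotient line bundle $L$ of $\psi^*\mathcal V$ of degree $l$. These data form an irreducible family. For its general member, $\psi$ is an embedding, with image $W$, and $H^0(\mathcal V(t))\to H^0(L(t))$ is injective, hence bijective. Set $E:=\ker(\mathcal V\to L)$. Then $E(t)$ has no cohomology and $E(t+1)$ is $0$-regular. Moreover $c_1(E(t+1))=p-3$ and $\chi(E(t+1))=\lfloor p^2/4\rfloor-\gamma=\theta$. These properties persist under small deformations.

\quad (c) Locally along $W=\{x_1=x_2=0\}$ we have $E\cong\Oo^3/\Oo\cdot(x_1,x_2,0)$. Thus $\Ex^2(E,E)=0$ and $\Ex^1(E,E)=\det N_W\otimes L^{-1}\otimes E|_W$. From $0\to N_W^\vee\otimes L\to E|_W\to L^{-1}(-\epsilon)\to0$ we get
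$$0\to N_W\to\Ex^1(E,E)\to M\to0,\qquad M:=\det N_W\otimes L^{-2}(-\epsilon),$$
and $\deg M=c$. Locally a section of $\Ex^1(E,E)$ is a first order perturbation of $(x_1,x_2,0)$ along $W$, and its image in $M$ is the perturbation of the third entry.

The sheaf $\mathcal End(E)$ is the kernel of a surjection $\mathcal End(\mathcal V)\to L^2(\epsilon)$, so its $H^2$ vanishes. The local-to-global spectral sequence gives $\Ext^2(E,E)=0$ and a surjection $\Ext^1(E,E)\to H^0(M)$, $\tau\mapsto s_\tau$. In particular the base $T$ of a miniversal deformation of $E$ is smooth.

Fix a plane $H$ transversal to $W$ and a set $Z$ of $c$ points of $W\cap H$. This is possible because $c\le\gamma$. Near a point of $W$ write the family over $T$ as $\Oo^3/\Oo\cdot(u_1,u_2,u_3)$. For $x\in Z$ and each small value of the parameter, $u_1=u_2=0$ defines one point of $H$ near $x$. Let $f_x$ be the value of $u_3$ at this point. It is a function on $T$, with $df_x(\tau)=s_\tau(x)$. These differentials are independent, since $\sharp Z=\deg M$. So the common zero locus of the $f_x$ is smooth, and it contains an arc whose tangent vector $\tau$ has $\mathrm{div}(s_\tau)=Z$.

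Let $\zeta$ be the parameter of this arc. Then $u_3=\zeta u_3'$, where $u_3'$ restricts to $s_\tau$ on $W$. For small $\zeta\ne0$ the singular scheme $u_1=u_2=u_3'=0$ consists of one reduced point near each $x\in Z$. This point is on $H$, because $f_x=0$. The deformed sheaf has homological dimension at most $1$ and finitely many singular points, so it is reflexive. Twist it by $t+1$.
\end{proof}

\section{The genera up to $G_A(d,m)$}\label{Sg}

The next result is close to those of \cite{Fl,BBEM,BE}, and it starts from the same curves. We prove it because we need all genera and all $m$.

\begin{proposition}\label{low}
If $m\ge5$ and $\frac{m^2+4m+15}4\le d\le\binom{m+2}2$, then every integer $0\le g\le G_A(d,m)$ is realized.
\end{proposition}

For $t\ge1$ let $C_t$ denote a curve with a resolution
$$0\to\Oo(-t-1)^t\to\Oo(-t)^{t+1}\to\Ii_{C_t}\to0,$$
and set $C_0=C_{-1}:=\emptyset$. Its degree is $d_t:=t(t+1)/2$. For $t\ge1$ its genus $\pi_t$ satisfies $\pi_1=0$ and $\pi_{t+1}-\pi_t=t^2-1$. These curves form an irreducible family, containing the union $K_t$ of the pairwise intersections of $t+1$ general planes. The resolution gives $\Ext^2(\Ii_{C_t},\Ii_{C_t}(-1))=0$, and so $h^1(N_{C_t}(-1))=0$ for smooth $C_t$. If $C_t$ and $C_u$ are disjoint, the tensor product of the resolutions shows that
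\begin{equation}\label{acy}
h^i(\Ii_{C_t\cup C_u}(t+u-1))=0\quad\text{for all }i
\end{equation}
(\cite[Lemma 2.1]{BEF}). This also holds for $u\in\{0,-1\}$.

Let $\Gamma$ be a set of $d_t$ points of a plane $H=\{x=0\}$, on no curve of degree $t-1$. Its Hilbert--Burch matrix is linear. Add to it $x$ times a general constant matrix. By Bertini's theorem outside $H$, we get a smooth $C_t$ with $C_t\cap H=\Gamma$. Two such general lifts of disjoint sets are disjoint.

\begin{lemma}\label{att}
Let $X$ be a smooth curve transversal to a plane $H$, with $h^1(N_X(-1))=0$. Let $P\subset H$ be a smooth curve of degree $e$, and $Z:=X\cap P\neq\emptyset$. Assume that for each $o\in Z$ no curve of degree $e-4$ in $H$ contains $Z\setminus\{o\}$. Then $X\cup P$ is smoothable and $h^1(N_{X\cup P})=0$.
\end{lemma}

\begin{proof}
Set $N:=N_{X\cup P}$. The kernel $N|_X(-Z)$ of $N\to N|_P$ contains $N_X(-1)$ with finite colength, so its $H^1$ vanishes. The bundle $N|_P$ is an extension of $\Oo_P(1)(Z)$ by $\Oo_P(e)$. The kernel of $N|_P\to T^1_o$ is an extension of $\Oo_P(1)(Z-o)$ by $\Oo_P(e)$. Since $\omega_P=\Oo_P(e-3)$, all these line bundles are non-special. Apply (F7).
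\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
The condition $h^0(\Ii(m-1))=0$ is preserved when we add components or smooth. By (F7) we may raise the degree, keeping the genus, by adding lines. So it suffices to realize $g$ in some degree at most $d$ by a curve with $h^1(N)=0$. Set $\alpha:=\lceil m/2\rceil$, $\beta:=\lfloor m/2\rfloor$ and $D:=d_\alpha+d_\beta\le(m+1)^2/4$. By (\ref{acy}), $G_A(D,m)+1=\pi_\alpha+\pi_\beta$.

\quad (a) Assume $g\le\pi_\alpha+\pi_\beta$. Going from $(1,1)$ to $(\alpha,\beta)$ by unit steps, and exchanging $\alpha$ and $\beta$ if necessary, write $g=\pi_t+\pi_u+i$. Here $1\le t\le\alpha$, $1\le u\le\beta$, and either $i=0$, or $t<\alpha$ and $1\le i<t^2$.

Take general $C_t$ and $C_u$, and a general rational curve $R$ of degree $D-d_t-d_u+1$. Their union lies on no surface of degree $m-1$. Indeed, take disjoint $K_\alpha\supseteq K_t$ and $K_\beta\supseteq K_u$. The lines of $K_\alpha$ not in $K_t$ form a connected or empty set, and likewise for $K_\beta$. With one more line they form a connected curve, to which $R$ specializes as a stable map. Now use (\ref{acy}).

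If $i>0$, set $e:=2+\lfloor\sqrt i\rfloor\le t+1$ and $\nu:=i+1-\binom{e-1}2$. Then $\binom{e-2}2<\nu\le\binom e2\le d_t$. A plane section of our general $C_t$ is a general set of points. Take a general plane curve $P$ of degree $e$ through $\nu$ of them. It is smooth and meets our curves nowhere else. By Lemma \ref{att} we may replace $C_t$ with a smoothing of $C_t\cup P$, which has genus $\pi_t+i$.

Join the three curves by two lines and smooth. The genus is $g$, and the degree is at most $D+\lceil m/2\rceil+3\le(m^2+4m+15)/4$.

\quad (b) Each $d'$ with $D<d'\le\binom{m+2}2$ can be written as
$$d'=d_t+d_u+e,\qquad t+u=m-1,\quad t>u\ge-1,\quad u+2\le e\le t+1.$$
For $0\le j\le m-3$ set $\nu:=d_t+d_u-\binom{m+1-e}2-j$. With $k:=t+1-e\ge0$ and $k':=e-1-u\ge1$ we have $m-3=2e-4+k-k'$, and
$$\nu=\binom e2+kk'-j\ge\frac{(e-2)(e-3)}2+2.$$
Fix a smooth curve $P$ of degree $e$ in a plane $H$. Take $\nu$ general points of $P$ and $\binom{m+1-e}2+j$ general points of $H$. Split them into sets $\Gamma_t,\Gamma_u$ of $d_t$ and $d_u$ points, so that each non-empty set meets $P$ and $\Gamma_t$ has at least $\binom{t+1-e}2$ points off $P$. Then $\sharp(\Gamma_t\cap P)\le h^0(\Oo_P(t-1))$, so $\Gamma_t$ is on no curve of degree $t-1$. Since $e>u$, the set $\Gamma_u$ is on no curve of degree $u-1$. Lift them to disjoint smooth curves $C_t,C_u$.

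The connected curve $X:=C_t\cup C_u\cup P$ is smoothable by Lemma \ref{att}. A form of degree $m-1$ vanishing on $X$ vanishes on $H$, and then it is zero by (\ref{acy}). Again by (\ref{acy}), $\chi(\Oo_X(m-1))=\binom{m+2}3+j$. So we realize $G_A(d',m)-j$ in degree $d'$. Adding a chord when $j=0$ gives $G_A(d',m)+1$ in degree $d'+1$. Since $G_A(d'+1,m)-G_A(d',m)=m-1$, we obtain all $g$ with $G_A(D,m)+1<g\le G_A(d,m)$.
\end{proof}

\section{Assertion $B(d,m,y)$}\label{Sb}

\quad{\bf Assertion} $B(d,m,y)$: Every integer $g$ with
$$0\le g\le U(m,y):=G_A(d,m)+\Phi(y)-2\lambda(y)-1$$
is realized for $(d,m)$.

\begin{lemma}\label{B}
Assume $m\ge5$, $y\ge1$, $q:=m-\lambda(y)\ge3$ and $2\le\theta(y)\le\varphi(q)+2$. Then $B(d,m,y)$ is true.
\end{lemma}

\begin{proof}
We fix $d$ and use induction on $y$, for all $m$ at once. Write $y=\binom{\lambda+1}2+\delta$ as usual.

\quad (a) Assume $y\le2$. Then $U(m,y)\le G_A(d,m)$. The bounds on $\theta(y)$ give $\frac{m^2+4m}3\le d\le\binom{m+2}2$. Since $m\ge5$, Proposition \ref{low} applies.

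\quad (b) Assume $y\ge3$ and $\theta(y)\ge3$. Set $b:=\lambda+1-\delta$. For $0\le a<\delta$ let $Y$ be the disjoint union of a smooth plane curve of degree $b$ and the double line $Y_{2,a}$. Its ideal sheaf is the product of the two ideal sheaves. So it is spanned in degree $b+\max\{2,a+1\}\le\lambda+2$, and it has a section in degree $b+a+1\le\lambda+1$. By Lemma \ref{A}, $A(q,\theta(y)-2,0)$ is true. Since $\chi(\Oo_{Y_{2,a}}(\lambda))=2\lambda+1+a$, Lemma \ref{res} realizes $U(m,y)-a$. Since $U(m,y-1)\ge U(m,y)-\delta$, we conclude by $B(d,m,y-1)$.

\quad (c) Assume $y\ge3$ and $\theta(y)=2$. Set $y':=y-\lambda-1\ge1$, so that $\lambda(y')\le\lambda-1$. For the pair $(d,m+1)$ the number $\theta(y')$ is $q+3\le\varphi(q+2)+2$, and $m+1-\lambda(y')\ge q+2$. So $B(d,m+1,y')$ is true. We have $G_A(d,m+1)-G_A(d,m)=d-\binom{m+2}2=y-2$. Hence (\ref{phi}) gives $U(m+1,y')\ge U(m,y)$. A genus realized for $(d,m+1)$ is realized for $(d,m)$.
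\end{proof}

\section{Proofs of Theorems \ref{i1} and \ref{i2} and of Corollary \ref{i3}}

We return to the notation of the introduction. Set
$$\bar y:=\binom{n+2}2-r,\qquad\theta_b:=\theta\Big(\binom{n+2}2-b\Big)=A_n+\varphi(p)-d-b.$$
Then $c_b=c(p,\theta_b)$, and $g_b=G_A(d,m)+\Phi(\binom{n+2}2-b)$ for $0\le b\le n+1$.

If $r>0$, then $\theta(\bar y)=\varphi(p)$ and $\lambda(\bar y+1)=n$. If $r=0$, then $\lambda(\bar y+1)=n+1$ and
$$\theta(\bar y+1)-\varphi(p-1)=A_{n+1}-(n+1)-d>0.$$
The last inequality is the maximality of $n$; for $n=m-4$ it follows from $A_{m-3}=m^2$. In both cases
\begin{equation}\label{bar}
\varphi(p-1)\le\theta(\bar y)\le\varphi(p),
\end{equation}
and $\bar y$ is the largest $y$ with $\theta(y)\le\varphi(m-\lambda(y))$.

\begin{proof}[Proof of Theorem \ref{i2}]
The integer $y$ of Proposition \ref{str} is at most $\bar y$. So $G(d,m)\le G_A(d,m)+\Phi(\bar y)=g_r$. Equality follows from \cite{HH3}, or from $A(p,\theta_r,0)$ and Lemma \ref{res} with a plane curve of degree $r$. Part (ii) is $B(d,m,\bar y)$, which is true by (\ref{bar}) and Lemma \ref{B}.

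The assumption in (iii) says that $\theta_b>\varphi(p-1)$. Suppose that $C$ realizes some $g\in J_b$ with $g>g_*$. Since $g>g_{b+1}$, Proposition \ref{str} gives $y$ with $\binom{n+2}2-b\le y\le\bar y$. Hence $\lambda(y)=n$ and $\theta(y)>\varphi(p-1)$. We get a sheaf $\Ff$ of type $(p,\theta,w)$ with $\theta\ge\theta_b$. By (F1), $\theta\le\varphi(p)$ and $w\ge0$. Take $Y$ and $z$ as in Lemma \ref{genus}, and set $k:=\deg Y$. By (\ref{deg}) we have $\theta=\theta_k$, so $r\le k\le b$.

If $Y$ is not planar, then (F5) and (\ref{gen}) give $k\ge2$ and $g\le g_k-k+2\le g_*$, a contradiction. So $Y$ is planar and $g=g_k-w-z$. By (\ref{rr}), $0\le z\le c_k-2w$. Therefore $g\ge g_k-c_k\ge g_b-c_b$. If $b=0$, then $z=0$ and $g\ge g_0-c_0/2$. In either case $g\notin J_b$, a contradiction.
\end{proof}

\begin{remark}\label{two}
For $(22,6)$ and $(34,8)$ we have $\theta(1)>\varphi(m)$, so Proposition \ref{str} gives $G(d,m)\le G_A(d,m)$. By Proposition \ref{low} the realized genera are exactly $0,\dots,G_A(d,m)$.
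\end{remark}

\begin{proof}[Proof of Theorem \ref{i1}]
We have
$$d\ge A_n-n\ge m^2-mp+2m+p+(p-2)(p-3)/3>m^2-mp.$$
So $p^2>36m$, and in particular $m\ge p>36$.

If $J_b$ contains an integer, then $c_b<2n$. Hence $\theta_b=\frac{p(p+1)}6-\frac{c_b}{p-1}>\frac{p(p-1)}6$. So Theorem \ref{i2} shows that our conditions are necessary.

Now let $g$ satisfy them. By Theorem \ref{i2}(ii) we may assume $g\ge g_r-2n$. Let $y\ge1$ be minimal with $v:=G_A(d,m)+\Phi(y)-g\ge0$. Then $v\le2n$ and $\bar y-2n\le y\le\bar y$. By (\ref{bar}),
$$\varphi(p)\ge\theta(y)\ge\varphi(p-1)-2n\ge2n+13.$$
Set $q:=m-\lambda(y)\ge p$.

\quad (a) If $2v\le c(q,\theta(y))$, then $A(q,\theta(y),v)$ is true. Lemma \ref{res}, with a plane curve as in (\ref{plane}), realizes $g$. This covers all cases with $q>p$, since then $c(q,\theta(y))\ge p(p+1)/3\ge4n$. We are left with
$$g=g_b-v>g_{b+1},\qquad r\le b\le n,\qquad c_b<2v\le2n.$$

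\quad (b) Assume $g\le g_*$. Then $n\ge b\ge2$. Take $\max\{r,2\}\le k\le n$ and $0\le a\le n+1-k$. By Remark \ref{extr}, $A(p,\theta_k,0)$ and Lemma \ref{res} with $Y=Y_{k,a}$ realize $g_k-k+2-a$. Since $g_k-g_{k+1}=n+1-k$, these values include all integers from $g_{n+1}$ to $g_*$.

\quad (c) Assume $g>g_*$. Since $g\notin J_b$, we have $b\ge1$ and $v\le c_b$. If $b=1$, we are in the case excluded in the statement. So $b\ge2$. Then $g_*<g\le g_2$, which forces $r\ge3$. Hence $v\le g_r-g<r-2\le b-2$.

We have $\lfloor p^2/4\rfloor-\theta_b\ge(p+1)(p-3)/12>2n>c_b$. So Proposition \ref{copl} gives a sheaf of type $(p,\theta_b,0)$ with $c_b\ge v$ coplanar ordinary singular points. Since $v<b$, a general plane curve of degree $b$ through $v$ of them is smooth and misses the others. Lemma \ref{res}, with $z=v$, realizes $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{i3}]
The Range B contains $\frac23m^2+O(m)$ degrees. We discard the $O(m^{3/2})$ degrees with $d>m^2-6m^{3/2}$ and the $O(m)$ degrees with $r=1$. We also discard those with $r=0$ and $c_0<2n$. There are at most $1+2n/(p-1)$ of these for each $n$, and so $O(m\log m)$ in all. By Theorem \ref{i1}, the remaining degrees with $r=0$ have no gap.

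Let $d=A_n-r$ with $2\le r\le n$. The differences $g_b-c_b-g_{b+1}$ decrease with $b$. So, by Theorem \ref{i1}, there is a gap if and only if $g_r-c_r-1>\max\{g_{r+1},g_*\}$, that is,
$$c_r+4\le r\le n-1-c_r.$$
Here $c_r=(p-1)/3$ if $p\equiv1\pmod3$, and $c_r=0$ otherwise. Summing over $n$, the number of degrees with a gap is asymptotic to
$$m^2\Big(\frac23\int_0^1x\,dx+\frac13\int_{2/5}^1\frac{5x-2}3\,dx\Big)=\frac{13}{30}m^2.$$
Dividing by $\frac23m^2$ gives $13/20$.
\end{proof}

\end{document}
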